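\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{prop}[sat]{Proposition}
\newtheorem*{sat*}{Theorem}
\newtheorem*{quest*}{Question}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{testing}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{remark}
\newtheorem*{bem}{Remark}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\BC}{\mathbb C}\newcommand{\BH}{\mathbb H}
\newcommand{\CB}{\mathcal B}\newcommand{\CG}{\mathcal G}\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}\newcommand{\CT}{\mathcal T}\newcommand{\CU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}\newcommand{\fe}{\mathfrak e}\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fj}{\mathfrak j}
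\newcommand{\fk}{\mathfrak k}\newcommand{\fl}{\mathfrak l}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fr}{\mathfrak r}\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}\newcommand{\fu}{\mathfrak u}\newcommand{\fw}{\mathfrak w}
\DeclareMathOperator{\cd}{cd}\DeclareMathOperator{\hl}{hl}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Prob}{Prob}\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[]{Lattices vs. Zariski Dense Groups of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a discrete, torsion free, Zariski dense subgroup of a simple Lie group is either a lattice or has cohomological dimension at most $n-r$, where $n$ and $r$ are the dimension and the rank of the symmetric space. This settles a conjecture of Connell, McReynolds and Wang.
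\end{abstract}

\maketitle

\section{Introduction}

Our goal is the following gap theorem:

\begin{sat}\label{main}
Let $G$ be a connected non-compact simple Lie group with finite center whose symmetric space $X$ has dimension $n$ and rank $r$. If a discrete, torsion free, Zariski dense subgroup $\Gamma\subset G$ is not a lattice, then $\cd(\Gamma)\le n-r$.
\end{sat}

Here $\cd(\Gamma)$ is the {\em cohomological dimension}, the largest $j$ such that $H^j(\Gamma;V)\ne0$ for some $\BZ\Gamma$-module $V$. We assume neither that $\Gamma$ is finitely generated nor that the injectivity radius of $M=\Gamma\backslash X$ is bounded from below. Torsion free lattices have dimension between $n-r$ and $n$ \cite{BS}. Since $\cd(\Gamma)$ bounds the homological dimension from above, Theorem \ref{main} proves Conjecture 1 in \cite{CMW2}, which is the same assertion for the homological dimension of finitely generated groups.

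The earlier bounds descend from the natural map of Besson, Courtois and Gallot \cite{BCG}. Kapovich \cite{Kapovich} used this map to bound the homological dimension of a Kleinian group, relative to its cusps, in terms of the critical exponent. His result was extended to the other groups of rank one in \cite{CFM}. In higher rank, Connell, McReynolds and Wang replaced the map by a flow \cite{CMW1}. Sharpening estimates of Fr\k{a}czyk and Lowe \cite{FL}, they obtained the following \cite{CMW2}:

\begin{sat*}[Connell--McReynolds--Wang]
Let $\Gamma$ be as in Theorem \ref{main}, with $G$ classical and $r\ge2$. Suppose that $\Gamma$ is finitely generated, that the injectivity radius of $M$ is bounded from below, and that the growth indicator of $\Gamma$ satisfies a certain regularity condition. Then $\Gamma$ has homological dimension less than $n-\alpha r$, where $\alpha$ is $\frac18$, $\frac3{16}$ or $\frac14$ according to the type of $G$.
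\end{sat*}

They point out that removing the hypothesis on the injectivity radius requires an understanding of the thin part of $M$. Most of the present paper is concerned with the thin part. For vanishing theorems below the rank with Banach coefficients, rather than arbitrary ones, see \cite{BBBS}.

\begin{bem}
Zariski density cannot be omitted: the cusp subgroups of a lattice of $\BQ$-rank one have dimension $n-1$. Theorem \ref{main} implies that a discrete, torsion free, Zariski dense group containing one of them is a lattice, as soon as $r\ge2$.
\end{bem}

In view of this remark, the proof needs some arithmetic input. Recall that a {\em horospherical subgroup} is the unipotent radical of a proper parabolic subgroup. We will use the following result \cite[Theorem 1.1]{BM}, which completes work of Oh and others:

\begin{sat*}[Benoist--Miquel]
If $G$ is simple of rank $r\ge2$, then every discrete Zariski dense subgroup which contains a lattice of a horospherical subgroup is a lattice in $G$.
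\end{sat*}

Part of our argument resembles the one by which Pankka and Souto \cite{PS} proved that Kleinian groups, possibly infinitely generated, with limit set of dimension less than $1$ are free. They use a contraction to get a global bound on an area, and observe that each ball in the thick part uses up a definite share of it. This confines everything to a bounded region modulo the thin part, and the thin part is then dealt with algebraically. It is this confinement which takes them from homological to cohomological dimension.

For us the contraction is not the natural map but averaging over large spheres. The quantity it bounds is the $L^2$-norm of the probability that a random Weyl cone hits a given compact set. Counting thick balls, we find that this probability is small on the thick part outside of a bounded set. That allows us to push the $(r-1)$-skeleton of the thick part properly to infinity, so that all cohomology in degrees above $n-r$ is detected by the thin part. We then show that the thin part can only carry such cohomology if the normalizer of some unipotent subgroup of $\Gamma$ is very large, and that this forces $\Gamma$ to contain a horospherical lattice.

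Section \ref{sec:alg} treats the thin part. In Section \ref{sec:proof} we reduce Theorem \ref{main} to two propositions. The first one, on the thick part, is proved in Section \ref{sec:thick}. Section \ref{sec:codim} describes subgroups of small codimension, and the second proposition is proved in Section \ref{sec:rational}.

\section{Algebraic preliminaries and the thin part}\label{sec:alg}

Since $\Gamma$ embeds discretely in the adjoint group, we assume from now on that $G$ is the identity component of $\Aut(\fg)$. The Zariski topology is the real one, even if $G$ is complex. An {\em algebraic group} is an open subgroup of the group of real points of a linear algebraic group. If $Q$ is such a group, then $X_Q$ is its quotient by a maximal compact subgroup, $\Rad(Q)$ is its radical and $R_u(Q)$ is its unipotent radical. Lie algebras are denoted by gothic letters, and $\hl$ stands for the Hirsch length.

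Let $\Lambda\subset G$ be discrete. We say that a connected unipotent subgroup $W\subset G$ is {\em $\Lambda$-rational} if $\Lambda\cap W$ is a lattice in $W$ or, equivalently, is Zariski dense in $W$. In this case $\log(\Lambda\cap W)$ spans a $\BQ$-form of $\fw$, and a connected subgroup of $W$ is $\Lambda$-rational if and only if its Lie algebra is defined over $\BQ$ \cite[Chapter II]{Rag}. If $H$ is the Zariski closure of $\Lambda$, then the Zariski closure $W_\Lambda$ of $\Lambda\cap R_u(H)$ is the largest $\Lambda$-rational subgroup normalized by $\Lambda$.

We need two standard facts. The first follows from a theorem of Auslander \cite[Theorem 8.24]{Rag}.

\begin{itemize}
\item[(A)] Let $\Lambda$ be a discrete Zariski dense subgroup of a Zariski connected algebraic group $Q$, and let $R$ be the largest amenable normal subgroup of $Q$. Then the image of $\Lambda$ in $Q/R$ is discrete, and $\Lambda\cap R$ is virtually polycyclic of Hirsch length at most $\dim X_R=\dim X_Q-\dim X_{Q/R}$.
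\item[(B)] Let $Q$ be semisimple, center free and without compact factors, and let $T\subset Q$ be a non-trivial algebraic torus. The set $F(T)$ of points of $X_Q$ whose geodesic symmetry normalizes $T$ is a non-empty, proper, totally geodesic subspace. It is invariant under the centralizer of $T$, and $F(T')\subset F(T)$ if $T\subset T'$.
\end{itemize}

\subsection{An upper bound for the dimension}
For $\Lambda\subset\Gamma$ set
\[
D(\Lambda)=\min\big(\hl(\Ker\pi)+\dim X_Q\big).
\]
The minimum is taken over all homomorphisms $\pi\colon\Lambda_0\to Q$ with discrete image and virtually polycyclic kernel, where $\Lambda_0\subset\Lambda$ has finite index and $Q$ is an algebraic group. This number does not increase when we pass to a subgroup, and does not change when we pass to a subgroup of finite index.

\begin{lem}\label{lem-D}
We have $\cd(\Lambda)\le D(\Lambda)$. Moreover, if $W$ is $\Lambda$-rational and not contained in $W_\Lambda$, then $D(N_\Lambda(W))<D(\Lambda)$.
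\end{lem}

\begin{proof}
Let $\pi\colon\Lambda_0\to Q$ realize the minimum. The group $\Lambda_0$ acts on the contractible manifold $X_Q$ with stabilizers of cohomological dimension $\hl(\Ker\pi)$. Since $\Lambda$ is torsion free, $\cd(\Lambda)=\cd(\Lambda_0)\le D(\Lambda)$.

By (A) we may assume that $Q$ is Zariski connected, semisimple, center free and without compact factors, and that $\pi$ has Zariski dense image. The group $\pi(\Lambda_0\cap W)$ is infinite. Otherwise $W$ would lie in the Zariski closure of $\Ker\pi$, hence in the radical of the Zariski closure of $\Lambda$, and hence in $W_\Lambda$. Being finitely generated and nilpotent, $\pi(\Lambda_0\cap W)$ thus has infinite center. Let $B$ be the Zariski identity component of the Zariski closure of this center.

Let $Q'$ be the identity component of the Zariski closure of $\pi(N_{\Lambda_0}(W))$. It normalizes $B$. If the claim fails, then $\dim X_{Q'}=\dim X_Q$, and $Q'$ acts transitively on $X_Q$. Since $Q'$ centralizes the maximal torus of the abelian group $B$, this torus is trivial by (B). So $B$ is unipotent, and $\pi(N_{\Lambda_0}(W))$ normalizes a lattice in $B$. It follows that $Q'$ fixes a non-zero vector of $\bigwedge^{\dim B}\mathfrak b$. The $Q$-orbit of this vector is compact, and hence is a point because $Q$ has no compact factors. Then $B$ is normal in $Q$, which is absurd.
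\end{proof}

\subsection{Posets of unipotent subgroups}
Fix a $\BZ\Gamma$-module $V$. If $\Lambda\subset\Gamma$ acts on a space $Z$, we write $H^*_\Lambda(Z)=H^*(E\Lambda\times_\Lambda Z;V)$. We denote by $CZ$ the cone over $Z$, which is a point if $Z$ is empty.

Let $W_0$ be a possibly trivial $\Lambda$-rational subgroup normalized by $\Lambda$. Denote by $\CU(\Lambda,W_0)$ the poset of $\Lambda$-rational subgroups strictly containing $W_0$, which we identify with its order complex. The next proof adapts the arguments of Quillen \cite{Quillen} and Bouc \cite{Bouc} for posets of $p$-subgroups.

\begin{lem}\label{lem-poset}
Set $\CU=\CU(\Lambda,W_0)$. Then
\begin{enumerate}
\item $H^j_\Lambda(\CU)=0$ if $j>D(N_\Lambda(W))$ for all $W\in\CU$, and
\item $H^j_\Lambda(C\CU,\CU)=0$ if $j>D(\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
We argue by descending induction on $\dim W_0$. Build $\CU$ by adding its vertices in order of decreasing dimension. Adding $W$ amounts to coning off the poset $\CU_{>W}$. The map $W'\mapsto N_{W'}(W)$ is order preserving, and $W\subsetneq N_{W'}(W)\subset W'$ because $W'$ is nilpotent. It is thus an $N_\Lambda(W)$-equivariant deformation retraction of $\CU_{>W}$ onto $\CU_W=\CU(N_\Lambda(W),W)$. By Shapiro's lemma, the relative cohomology of each step of the construction is a product of groups $H^j_{N_\Lambda(W)}(C\CU_W,\CU_W)$. So (1) follows from the induction hypothesis (2).

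If $W_0\ne W_\Lambda$, then the inclusions $W\subset WW_\Lambda\supset W_\Lambda$ show that $\CU$ is contractible, and (2) is clear. If $W_0=W_\Lambda$, then Lemma \ref{lem-D} and (1) show that both $H^{j-1}_\Lambda(\CU)$ and $H^j(\Lambda;V)$ vanish for $j>D(\Lambda)$. Now (2) follows from the long exact sequence of the pair.
\end{proof}

\subsection{The thin part}
For $\epsilon>0$ let $X^{<\epsilon}$ be the set of points moved less than $\epsilon$ by some non-trivial element of $\Gamma$. Let $M^{<\epsilon}$ be its image in $M$, and $M^{\ge\epsilon}$ the complement of this image. By the Margulis lemma there is $\mu\in(0,1)$ such that the elements of $\Gamma$ which move any given point less than $\mu$ generate a virtually nilpotent group.

\begin{prop}\label{thin}
Suppose that $D(N_\Gamma(W))\le n-r$ for every non-trivial $\Gamma$-rational subgroup $W$. Then the restriction $H^j(M;V)\to H^j(M^{<\mu};V)$ is zero for all $j>n-r$.
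\end{prop}

\begin{proof}
It suffices to find a $\Gamma$-complex $Y$ with $H^j_\Gamma(Y)=0$ for $j>n-r$, together with an equivariant map $X^{<\mu}\to Y$.

Let $\CT$ be the poset of non-empty proper totally geodesic subspaces of $X$. They all have dimension at most $n-r$, by a theorem of Berndt and Olmos \cite{BO}. Denote by $\Gamma_\tau$ the stabilizer of a simplex $\tau$ of $\CT$. We let $Y$ be the following subcomplex of the join $\CT*\CU(\Gamma,1)$:
\[
Y=\CU(\Gamma,1)\cup\bigcup_\tau\tau*\CU(\Gamma_\tau,1).
\]
By Lemma \ref{lem-poset} and our hypothesis, $H^j_\Gamma(\CU(\Gamma,1))=0$ for $j>n-r$. Now add the joins in order of increasing $\dim\tau$. The orbit of a simplex $\tau$ of dimension $i$ contributes to the relative cohomology in degree $j$ the group
\[
H^{j-i}_{\Gamma_\tau}\big(C\CU(\Gamma_\tau,1),\CU(\Gamma_\tau,1)\big).
\]
The smallest subspace $F$ in the chain $\tau$ has dimension at most $n-r-i$, and $\Gamma_\tau$ embeds discretely in $\Isom(F)$. Hence $D(\Gamma_\tau)\le n-r-i$, and by Lemma \ref{lem-poset} the contribution vanishes for $j>n-r$.

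It remains to construct the map. A partition of unity maps $X^{<\mu}$ equivariantly to the complex whose simplices are the finite sets $s\subset\Gamma\setminus\{1\}$ which generate a virtually nilpotent group. The Zariski identity component of the Zariski closure of $\langle s\rangle$ is non-trivial and nilpotent. It is thus the direct product of a torus $T_s$ and a unipotent group. Let $W_s$ be the Zariski closure of the group of unipotent elements in $\langle s\rangle$. At least one of $T_s$ and $W_s$ is non-trivial, and both increase with $s$.

Given a chain $s_0\subset\dots\subset s_k$, every $W_{s_i}$ commutes with every $T_{s_j}$. By (B), the non-trivial $W_{s_i}$ and the subspaces $F(T_{s_j})$ with $T_{s_j}\neq1$ therefore span a simplex of $Y$. Send the barycenter of $s$ to the midpoint of the edge $[F(T_s),W_s]$, or to the one endpoint which is defined, and extend linearly over the barycentric subdivision.
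\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

The rest of the paper is taken up by the proofs of the two statements below. In both of them $r\ge2$, and $\Gamma\subset G$ is discrete and torsion free.

\begin{prop}\label{thick}
If $\Gamma$ is not a lattice, then for every module $V$ and every $j>n-r$ the restriction $H^j(M;V)\to H^j(M^{<\mu};V)$ is injective.
\end{prop}

\begin{prop}\label{horo}
If $\Gamma$ is Zariski dense and $D(N_\Gamma(W_0))>n-r$ for some non-trivial $\Gamma$-rational subgroup $W_0$, then some horospherical subgroup of $G$ is $\Gamma$-rational.
\end{prop}

Granting them, we deduce the theorem:

\begin{named}{Theorem \ref{main}}
Let $G$ be a connected non-compact simple Lie group with finite center whose symmetric space $X$ has dimension $n$ and rank $r$. If a discrete, torsion free, Zariski dense subgroup $\Gamma\subset G$ is not a lattice, then $\cd(\Gamma)\le n-r$.
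\end{named}

\begin{proof}
Since $M$ is an open aspherical $n$-manifold, we have $\cd(\Gamma)\le n-1$. We may thus assume that $r\ge2$. By the Benoist--Miquel theorem, no horospherical subgroup is $\Gamma$-rational. Proposition \ref{horo} then shows that the hypothesis of Proposition \ref{thin} holds. For $j>n-r$ the restriction of $H^j(M;V)=H^j(\Gamma;V)$ to the thin part is therefore zero. It is also injective, by Proposition \ref{thick}. Hence $H^j(\Gamma;V)=0$.
\end{proof}

\section{Pushing the thick part to infinity}\label{sec:thick}

In this section $r\ge2$ and $\Gamma$ has infinite covolume. Let $\Delta$ be the spherical building at infinity of $X$. It has dimension $r-1$, and we denote by $\CB$ its space of chambers. For $x\in X$ and $c\in\CB$, let $V(x,c)$ be the Weyl cone with tip $x$ over $c$. Let $\nu_x$ be the probability measure on $\CB$ which is invariant under the stabilizer of $x$.

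There is a constant $b$ such that $\nu_y\le b\nu_x$ whenever $d(x,y)\le1$. Recall also that the rays from $x$ and $y$ to a common point at infinity stay within distance $d(x,y)$ of each other.

\subsection{A bounded diameter lemma}
Fix $o\in X$ with stabilizer $K$, and write the Weyl cones with tip $o$ as $kA^+o$. Since $G$ is simple of higher rank, there are $C_0,\beta>0$ such that
\begin{equation}\label{eq-decay}
|\langle\pi(g)v,w\rangle|\le C_0e^{-\beta d(o,go)}\Vert v\Vert\,\Vert w\Vert
\end{equation}
for all $K$-fixed vectors $v,w$ of every unitary representation $\pi$ without invariant vectors \cite{Cowling,Oh}. This applies to $L^2(\Gamma\backslash G)$.

Given a compact set $C\subset M$ with preimage $\tilde C\subset X$, consider the $\Gamma$-invariant function
\[
u_C(x)=\nu_x\{c\in\CB\ \vert\ V(x,c)\cap\tilde C\ne\emptyset\}.
\]
Say that a chamber $c$ {\em escapes} if the projection $V(x,c)\to M$ is proper. This does not depend on $x$.

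\begin{lem}\label{lem-bounded}
For all $\eta>0$ and $\epsilon\in(0,1)$, the set $\{x\in M^{\ge\epsilon}\ \vert\ u_C(x)\ge\eta\}$ is bounded. Moreover, almost every chamber escapes.
\end{lem}

\begin{proof}
Choose $\Sigma\subset A^+$ such that $\Sigma o$ is a maximal $1$-separated subset of $A^+o$. Let $f$ be the characteristic function of the closed $2$-neighborhood of $C$, and set
\[
\Phi(go)=\sum_{a\in\Sigma}\int_Kf(gkao)\,dk.
\]
By \eqref{eq-decay}, the summand corresponding to $a$ has $L^2$-norm at most $C_0e^{-\beta d(o,ao)}\Vert f\Vert$. As $\Sigma$ grows polynomially, we obtain the global bound $\Vert\Phi\Vert_{L^2(M)}<\infty$.

If $V(x,c)$ meets $\tilde C$ and $d(x,y)\le1$, then $V(y,c)$ meets the closed $1$-neighborhood of $\tilde C$. Hence $\Phi(y)\ge u_C(x)/b$. Each point $x\in M^{\ge\epsilon}$ with $u_C(x)\ge\eta$ is thus the center of an embedded ball of radius $\epsilon/2$ which contributes a definite amount to $\Vert\Phi\Vert^2$. Only finitely many such balls can be pairwise disjoint, and the first claim follows.

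For the second claim take $g$ with $\Phi(go)<\infty$. For almost every $k$ only finitely many of the numbers $f(gkao)$ are non-zero, so that $gkA^+o\cap\tilde C$ is bounded. Now let $C$ run through an exhaustion of $M$.
\end{proof}

\subsection{Random maps to the building}
We will use random cones in $\Delta$, an idea which comes from \cite{Gromov,LMM}. For a finite set $E\subset\CB$, let $|E|\subset\Delta$ be the union of its closed chambers. Let $E^+$ be the set of chambers which lie on a minimal gallery between two elements of $E$. The operation $E\mapsto E^+$ is monotone and $G$-equivariant, and the cardinality of $E^+$ is bounded in terms of that of $E$. For a tuple $\mathbf c=(c_0,\dots,c_j)$ of chambers with $j\le r-1$, let $E(\mathbf c)$ be the result of applying this operation $r-1$ times to $\{c_0,\dots,c_j\}$.

\begin{lem}\label{lem-building}
\begin{enumerate}
\item Every map from a sphere of dimension at most $r-2$ to $|E|$ is null-homotopic in $|E^+|$.
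\item There is $C_1$ with the following property. If $x_0,\dots,x_j$ are within distance $1$ of $x$ and $B\subset\CB$ is a Borel set, then
\[
(\nu_{x_0}\otimes\dots\otimes\nu_{x_j})\{\mathbf c\ \vert\ E(\mathbf c)\cap B\ne\emptyset\}\le C_1\nu_x(B).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (1), homotope the map into the $(r-2)$-skeleton of $|E|$, and let $\xi$ be the barycenter of some $c\in E$. The antipodes of $\xi$ are interior points of chambers. So every point of this skeleton is joined to $\xi$ by a unique shortest path. If the point lies in the chamber $c'\in E$, then the path runs in the convex hull of $c$ and $c'$, which is the union of the minimal galleries between them \cite{AB}. Contract along these paths.

For (2), note that the relation $c\in E(\mathbf c)$ is Borel, and that $E(\mathbf c)$ has at most $N$ elements for some constant $N$. The formula
\[
B\mapsto\int\#(E(\mathbf c)\cap B)\,d\nu_x^{\otimes(j+1)}(\mathbf c)
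\]
thus defines a measure on $\CB$ of mass at most $N$. It is invariant under the stabilizer of $x$, and hence is at most $N\nu_x$. Take $C_1=b^rN$.
\end{proof}

\subsection{Proof of Proposition \ref{thick}}
Triangulate $M$ finely, and choose a subcomplex $M'$ with $M^{\ge\mu}\subset M'\subset M^{\ge\mu/2}$. Suppose that a class in $H^j(M;V)$ vanishes on $M^{<\mu}$, and hence on $M\setminus M'$. Its Poincar\'e dual is then represented by a locally finite cycle in $M'$ of dimension $n-j\le r-1$, with coefficients in $V$ twisted by the orientation character. We have to show that this cycle bounds a locally finite chain in $M$.

Set $\delta=\mu/100$. Lift a maximal $\delta$-separated subset of $M^{\ge\mu/2}$ to $X$, and let $\CN$ be the nerve of the family of open $\delta$-balls centered at the points so obtained. We identify the vertices of $\CN$ with these points. The group $\Gamma$ acts freely on $\CN$, and the vertices of each simplex lie in distinct orbits. There is also a number $d$ such that every vertex belongs to at most $d$ simplices.

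Let $\iota\colon\CN\to X$ be an equivariant map which sends each simplex into the convex hull of its vertices. A partition of unity gives a proper map $M'\to\Gamma\backslash\CN$ whose composition with $\iota$ is properly homotopic to the inclusion. So it is enough to consider cycles coming from $Z=\Gamma\backslash\CN^{(r-1)}$. The locally finite homology of $Z\times[0,\infty)$ vanishes for all local coefficients. It therefore suffices to prove:

\medskip
\noindent{\em The map $\iota\colon Z\to M$ extends to a proper map $Z\times[0,\infty)\to M$.}
\medskip

Fix $\eta>0$ with $rC_1\eta(2d)^r<1$. By Lemma \ref{lem-bounded} we can assign to each vertex $v$ of $Z$ a possibly empty compact set $C_v\subset M$ with $u_{C_v}(v)<\eta$, in such a way that every compact subset of $M$ is contained in all but finitely many $C_v$. For a vertex $v$ of $\CN$, let $B_v$ be the set of chambers $c$ such that $V(v,c)$ meets $\tilde C_v$ or $c$ does not escape. Then $\nu_v(B_v)<\eta$.

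We claim that there is an equivariant choice of chambers $c_v$, indexed by the vertices of $\CN$, such that
\begin{equation}\label{eq-avoid}
E(\mathbf c_\sigma)\cap B_v=\emptyset
\end{equation}
for every simplex $\sigma$ of $\CN^{(r-1)}$ and every vertex $v$ of $\sigma$. Here $\mathbf c_\sigma$ lists the chambers of the vertices of $\sigma$.

Suppose first that we choose $c_v$ at random with law $\nu_v$, independently for the different orbits. By Lemma \ref{lem-building}, condition \eqref{eq-avoid} fails for a given $\sigma$ with probability at most $rC_1\eta$. Now enumerate the orbits of vertices and fix the chambers one at a time. Each choice affects the conditional probabilities of failure of at most $d$ orbits of simplices. By Markov's inequality, we can make it so that none of them is multiplied by more than $2d$. After its at most $r$ vertices have been treated, the conditional probability of failure for $\sigma$ is either $0$ or $1$, and it is at most $rC_1\eta(2d)^r<1$. This proves the claim.

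Send each vertex $v$ to the barycenter of $c_v$. Using Lemma \ref{lem-building}(1), extend this skeleton by skeleton to an equivariant map $\phi\colon\CN^{(r-1)}\to\Delta$. We do so in such a way that an $i$-simplex $\sigma$ is mapped to the union of the chambers obtained from $\mathbf c_\sigma$ by $i$ applications of $E\mapsto E^+$. In particular, $\phi(\sigma)\subset|E(\mathbf c_\sigma)|$.

Let $\psi(z,t)$ be the point at distance $t$ from $\iota(z)$ on the ray towards $\phi(z)$. The map $\psi$ is continuous and equivariant. If $z\in\sigma$ and $v$ is a vertex of $\sigma$, then $\psi(z,t)$ is within distance $1$ of a point at distance $t$ from $v$ in one of the cones $V(v,c)$ with $c\in E(\mathbf c_\sigma)$. By \eqref{eq-avoid}, these finitely many chambers escape. So the induced map $Z\times[0,\infty)\to M$ is proper on each $\sigma\times[0,\infty)$. Again by \eqref{eq-avoid}, the image of $\sigma\times[0,\infty)$ misses a compact set $C$ as soon as $C_v$ contains the closed $1$-neighborhood of $C$. This is the case for all but finitely many simplices of $Z$, and so the map is proper.\qed

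\section{Subgroups of small codimension}\label{sec:codim}

We turn to Proposition \ref{horo}. Let $H$ be the Zariski identity component of the Zariski closure of $N_\Gamma(W_0)$. For the rest of the paper we are in the following situation:

\begin{itemize}
\item[($\star$)] $\Gamma$ is Zariski dense in $G$, the group $\Lambda=\Gamma\cap H$ is Zariski dense in $H$, the group $W=W_\Lambda$ is non-trivial, and $D(\Lambda)>n-r$.
\end{itemize}

Set $\Lambda_W=\Lambda\cap W$. Since $\Lambda$ preserves a lattice in $\fw$, the group $H$ acts on $\fw$ with determinant $1$, and the Zariski closure of its image in $\GL(\fw)$ is defined over $\BQ$.

By a theorem of Borel and Tits \cite{BT}, $H$ lies in a proper parabolic subgroup $P$ whose unipotent radical $U$ contains $R_u(H)$. Choose a Levi decomposition $P=LU$ such that $\fl$ contains a reductive Levi subalgebra $\fr=\fs\oplus\ft$ of $\fh$. Here $\fs$ is semisimple and $\ft$ is the center of $\fr$.

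Consider the polycyclic group $\Lambda_1=\Lambda\cap\Rad(H)$. Since
\[
[\Lambda,\Lambda_1]\subset\Lambda\cap R_u(H)=\Lambda_W,
\]
the discrete subgroup $\Lambda_1/\Lambda_W$ of $H/W$ is central. The identity component of its Zariski closure is a product $Z_c\times Z_s\times Z_u$ of a compact torus, a split torus and a unipotent group. A finite index subgroup of $\Lambda_1/\Lambda_W$ projects to a discrete subgroup of the vector group $Z_s\times Z_u$. Let $A'$ be the linear span of this projection, so that $\dim A'=\hl(\Lambda_1)-\dim W$.

Let $\ft'\subset\ft$ be the subspace corresponding to $A'\cap Z_s$, and let $\fw'\subset\fu$ be the Lie algebra of the preimage of $Z_u$ in $H$. Then
\begin{equation}\label{eq-hirsch}
[\fh,\fw']\subset\fw\subset\fw'\quad\hbox{and}\quad\hl(\Lambda_1)\le\dim\ft'+\dim\fw'.
\end{equation}

\subsection{Good ideals}
We say that an ideal $\ff$ of $\fr$ is {\em good} if it is an ideal of $\fl$ and $[\ff,\fu]\subset\fw$. Let $I(\ff)\subset\fw$ be the subalgebra generated by $[\ff,\fw]$.

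\begin{lem}\label{lem-good}
If $\ff\ne0$ is good, then $I(\ff)$ is the Lie algebra of a horospherical subgroup. Both $I(\ff)$ and $\ff+I(\ff)$ are ideals of $\fp$, and the centralizer of $\fw$ in $\fg$ is contained in $\fw$.
\end{lem}

\begin{proof}
As $\ff$ acts semisimply, $[\ff,\fw]=[\ff,\fu]$, and $\fu$ is the sum of this subspace and of the centralizer of $\ff$ in $\fu$. Both $\fl$ and this centralizer normalize $[\ff,\fu]$. So $I(\ff)$ and $\ff+I(\ff)$ are ideals of $\fp$.

The algebra $\fu_\BC$ is generated by irreducible $\fl_\BC$-modules $\fu_\alpha$, one for each simple root $\alpha$ which is not a root of $\fl_\BC$. Each $[\ff_\BC,\fu_\alpha]$ is either $0$ or $\fu_\alpha$. Hence $I(\ff)_\BC$ is the ideal generated by those $\fu_\alpha$ on which $\ff$ acts non-trivially, and this is the nilradical of a parabolic subalgebra.

Finally, in a simple Lie algebra the nilradical of a proper parabolic subalgebra contains its own centralizer. Applied to $\fu$, this gives $I(\ff)\ne0$. Applied to $I(\ff)$, it gives the last claim.
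\end{proof}

Good ideals thus produce horospherical subgroups of $W$. The difficulty, to be addressed in Section \ref{sec:rational}, is that these subgroups have no evident reason to be $\Gamma$-rational.

\subsection{A dichotomy}
Let $\fj$ be the sum of the good non-compact simple ideals of $\fs$, and let $J$ be the corresponding connected group. Then $JW$ is a closed normal subgroup of $H$. Call a group $\Lambda'$ with $\Lambda_W\subset\Lambda'\subset\Lambda$ {\em recurrent} if infinitely many elements of $\Lambda'/\Lambda_W$ are mapped into some compact subset of $H/JW$. This property passes to finite index subgroups containing $\Lambda_W$. It implies that $\fj\ne0$, because $\Lambda/\Lambda_W$ is discrete in $H/W$.

\begin{lem}\label{lem-dichotomy}
Either $\Lambda$ is recurrent, or there is a non-zero $x\in\ft'$ such that $\BR x$ is good.
\end{lem}

\begin{proof}
Suppose that $\Lambda$ is not recurrent. Then $\Lambda/\Lambda_W$ maps to $H/JW$ with finite kernel and discrete image. Let $\fs_1$ be the sum of the non-compact simple ideals of $\fs$ which are not good. By (A), the map from $\Lambda$ to the quotient of $H$ with Lie algebra $\fs_1$ has discrete image and virtually polycyclic kernel. Being normal, this kernel is virtually contained in $\Lambda_1$. Take an Iwasawa decomposition $\fs_1=\fk_1\oplus\fa_1\oplus\fn_1$. From ($\star$) and \eqref{eq-hirsch} we get
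\begin{equation}\label{eq-count}
n-r<\dim\fa_1+\dim\fn_1+\dim\ft'+\dim\fw'.
\end{equation}

Choose an Iwasawa decomposition of $\fl$ whose split abelian part contains $\fa_1\oplus\ft'$ and whose nilpotent part $\fn_L$ contains $\fn_1$. We have $\dim\fn_L+\dim\fu=n-r$. By \eqref{eq-count}, the dimension of $\fa_1\oplus\ft'$ exceeds that of the module $\fn_L/\fn_1\oplus\fu/\fw'$, on which it acts diagonalizably. So some non-zero $x\in\fa_1\oplus\ft'$ acts trivially on this module.

By \eqref{eq-hirsch} and semisimplicity, $x$ acts trivially on $\fu/\fw$. Now, $x$ has twice as many non-zero eigenvalues on $\fl$ as on $\fn_L$, and twice as many on $\fs_1$ as on $\fn_1$. So it also acts trivially on $\fl/\fs_1$. The kernel of the action of $\fs_1\oplus\ft'$ on $\fl/\fs_1\oplus\fu/\fw$ is therefore a non-zero ideal. A simple ideal of $\fs_1$ contained in this kernel would be good. Hence the kernel lies in $\ft'$, and each of its non-zero elements spans a good ideal.
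\end{proof}

\section{Proof of Proposition \ref{horo}}\label{sec:rational}

We keep the notation of Section \ref{sec:codim}. We treat first the second alternative in Lemma \ref{lem-dichotomy}. The first alternative then splits into two cases, according to whether the restricted Weyl group of $G$ contains $-1$.

\subsection{A good central element}
The following argument is a variant of Margulis' proof of superrigidity. The idea of running that proof on a large subgroup of a Zariski dense discrete group appears in \cite{CV}.

\begin{lem}\label{lem-torus}
If some non-zero $x\in\ft'$ spans a good ideal, then there is a $\Gamma$-rational horospherical subgroup.
\end{lem}

\begin{proof}
Let $U_x\subset W$ be the horospherical subgroup with Lie algebra $I(\BR x)$. Fix a field automorphism $\sigma$ of $\BC$, and let it act semilinearly on $\fg_\BC$ by means of a Chevalley basis. Let $\fg'$ be one of the at most two simple ideals of $\fg_\BC$, and let $G'$ be its complex adjoint group. Define $\rho\colon\Gamma\to G'$ by
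\[
\rho(\gamma)=\sigma\Ad(\gamma)\sigma^{-1}\vert_{\fg'}.
\]
This homomorphism is injective and preserves unipotency, and its image is dense in the complex Zariski topology. Its restriction to $\Lambda_W$ extends to a polynomial homomorphism $\tilde\rho\colon W\to G'$. Denote by $\hat W$ and $\hat U_x$ the graphs of $\tilde\rho$ over $W$ and $U_x$.

Let $\CB'$ be the flag variety of $G'$. The action of $\Gamma$ on $\CB$ is amenable, and so there is a $\rho$-equivariant measurable map $\varphi\colon\CB\to\Prob(\CB')$ \cite[Section 4.3]{Zimmer}. The closed subgroup
\[
\CG=\{(g,g')\in G\times G'\ \vert\ \varphi(gc)=g'\varphi(c)\ \hbox{for almost all}\ c\in\CB\}
\]
contains the graph of $\rho$.

\medskip
\noindent{\em Step 1: $\CG$ contains $\hat U_x$.}
Let $\hat\Lambda_1$ be the graph of $\rho$ over $\Lambda_1$. Passing to a finite index subgroup which still contains $\Lambda_W$, we may assume that $\hat\Lambda_1$ lies in the identity component of its real Zariski closure. Modulo $\hat W$, this component is the product of a compact torus and a vector group. Let $\Xi$ be the preimage of the product of the compact torus with the span of the projection of $\hat\Lambda_1$ to the vector group.

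Then $\hat\Lambda_1$ is a cocompact lattice in $\Xi$, and $\Xi$ normalizes $\hat U_x$. The projection of $\Xi$ to $G$ is the preimage of $Z_c\times A'$. Hence $\Xi$ contains a one-parameter group $s_t=(\exp(tx),b_t)$.

Since $x$ is central in $\fl$, the group $\exp(\BR x)$ fixes every chamber containing the simplex associated with the parabolic subgroup opposite to $P$ with Levi factor $L$. The $U$-translates of these chambers have full measure, and $U$ is the product of $U_x$ and of the centralizer of $x$ in $U$. So almost every chamber is $U_x$-equivalent to a chamber fixed by $\exp(\BR x)$. By Fubini's theorem, almost every chamber is thus $U_x$-equivalent to a fixed chamber $c$ for which
\[
F(g,g')=g'^{-1}\varphi(gc)
\]
defines almost everywhere a measurable map $F\colon\hat\Lambda_1\backslash\Xi\to\Prob(\CB')$. We have $F(ys_t)=b_t^{-1}F(y)$.

The probability measure $\int F(y)\,dy$ on the projective variety $\CB'$ is invariant under $b_t$. By Poincar\'e recurrence, it is supported on the common fixed points of the hyperbolic and unipotent parts of $b_t$. So $b_t$ acts on almost every $F(y)$ through its elliptic part $e_t$. Choose a metric $d$ on $\Prob(\CB')$ which induces the weak topology and is invariant under the relatively compact group $\{e_t\}$. For $w\in\hat W$ and all $t$ we then have
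\[
\int d\big(F(yw),F(y)\big)\,dy=\int d\big(F(ys_{-t}ws_t),F(y)\big)\,dy.
\]
If $s_{-t}ws_t\to1$ as $t\to\infty$ or as $t\to-\infty$, then the right side tends to $0$. Such elements $w$ generate $\hat U_x$, and so $F$ is invariant under $\hat U_x$.

Since $\hat U_x$ is normal in $\Xi$, this means that $\varphi(ugc)=\tilde\rho(u)\varphi(gc)$ for almost all $u\in U_x$ and $(g,g')\in\Xi$. This statement depends only on the $\Xi$-orbit of $c$, and so it holds for almost every chamber. By Fubini's theorem, the group $\CG$ contains almost every element of $\hat U_x$, and hence all of them.

\medskip
\noindent{\em Step 2: $\rho$ is algebraic.}
The group $K'=\CG\cap G'$ is normalized by $\rho(\Gamma)$. It fixes a probability measure on $\CB'$, and so it is amenable \cite[Section 3.2]{Zimmer}. We claim that its Lie algebra $\fk'$ is zero. The complex span of the radical of $\fk'$ is a solvable ideal of $\fg'$, and hence is zero. So $\fk'$ is compact and semisimple. If $\fk'\ne0$, then it spans $\fg'$ and is a compact real form. Its normalizer is then compact, which is impossible because $\rho(\Gamma)$ contains non-trivial unipotent elements.

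The projection to $\fg$ of the Lie algebra of $\CG$ is $\Gamma$-invariant, and it is non-zero by Step 1. So this Lie algebra is the graph of a homomorphism $\tau\colon\fg\to\fg'$ satisfying $\tau\Ad(\gamma)=\Ad(\rho(\gamma))\tau$ for all $\gamma\in\Gamma$. If $\tau$ were zero, then $\varphi$ would be essentially constant. The group $\rho(\Gamma)$ would then lie in the discrete amenable group $K'$ and be virtually solvable, contradicting its Zariski density.

Combining the maps $\tau$ for the simple ideals of $\fg_\BC$, we obtain an endomorphism $\tau_\BC$ of $\fg_\BC$. Its image is invariant under the Zariski dense group $\sigma\Ad(\Gamma)\sigma^{-1}$, and projects non-trivially to each simple ideal. So $\tau_\BC$ is an automorphism, and $\tau_\BC^{-1}\sigma$ is a $\sigma$-semilinear automorphism of $\fg_\BC$ which commutes with $\Ad(\Gamma)$.

\medskip
\noindent{\em Step 3: Conclusion.}
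The automorphism $\tau_\BC^{-1}\sigma$ fixes $\log\Lambda_W$ pointwise. Its restriction to $\fw_\BC$ is therefore the action of $\sigma$ determined by the $\BQ$-form of $\fw$. It also permutes the nilradicals of parabolic subalgebras of $\fg_\BC$. The sum $\mathfrak v$ of those nilradicals which are contained in $\fw_\BC$ is thus invariant under every $\sigma$, and so is defined over $\BQ$. It is non-zero because it contains $I(\BR x)$.

Fix a Borel subalgebra whose nilradical contains $\fw_\BC$. Taking orthogonal complements for the Killing form, we see that each parabolic subalgebra whose nilradical lies in $\fw_\BC$ contains this Borel subalgebra. So $\mathfrak v$ is the nilradical of their intersection. Its real points form the Lie algebra of a $\Gamma$-rational horospherical subgroup.
\end{proof}

\subsection{Closed orbits}
Here we intersect $H$ with its conjugates in general position. Closed orbits are used in a similar way in \cite{BM}.

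\begin{lem}\label{lem-closed}
Suppose that $\fj\ne0$. Let $H'$ be a Zariski connected algebraic group with $W\subset H'\subset H$ in which $\Gamma\cap H'$ is Zariski dense. Then every compact subset of $G/H'$ contains only finitely many points $\gamma H'$ with $\gamma\in\Gamma$.
\end{lem}

\begin{proof}
Let $\gamma_i=g_ih_i$ be a sequence in $\Gamma$ with $g_i$ bounded and $h_i\in H'$. We have to find a subsequence along which $\gamma_iH'$ is constant.

A suitable multiple $\fw_\BZ$ of the $\BZ$-span of $\log\Lambda_W$ is a lattice in $\fw$ contained in $\log\Lambda_W$ \cite[Chapter II]{Rag}. The groups $\Ad(\gamma_i)\fw_\BZ$ have bounded covolume in their linear spans, because $h_i$ has determinant $1$ on $\fw$. They contain no short vectors, because $\Gamma$ is discrete. By Minkowski's theorem they have bounded bases. These bases consist of logarithms of unipotent elements of $\Gamma$, and so only finitely many of them occur. We may thus assume that all the $\gamma_1^{-1}\gamma_i$ preserve $\fw_\BZ$.

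The Zariski closure $\bar H$ of the image of $H'$ in $\GL(\fw)$ is connected and defined over $\BQ$. It has no non-trivial $\BQ$-characters, because its integral points are Zariski dense. By Chevalley's theorem, it is the stabilizer of a rational vector $v$ in some $\BQ$-representation of $\GL(\fw)$. The vectors $\gamma_1^{-1}\gamma_iv=\gamma_1^{-1}g_iv$ are bounded and lie in a lattice, so we may assume that they all agree. Finally, Lemma \ref{lem-good} shows that the centralizer of $\fw$ lies in $\fh'$. Hence $H'$ has finite index in the stabilizer of $v$ in $N_G(W)$, and the claim follows.
\end{proof}

\begin{lem}\label{lem-recurrent}
If $\Lambda$ is recurrent and the restricted Weyl group of $G$ contains $-1$, then there is a $\Gamma$-rational horospherical subgroup.
\end{lem}

\begin{proof}
Consider the Zariski connected normal algebraic subgroups $H'$ of $H$ which contain $W$ and for which $\Lambda'=\Gamma\cap H'$ is recurrent and Zariski dense in $H'$. The group $H$ is one of them, and we choose one of minimal dimension.

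Since $H'$ is normal, its reductive Levi subalgebra $\fr'=\fh'\cap\fr$ is also the projection of $\fh'$ to $\fl$. The ideal $\fj'=\fh'\cap\fj$ is good. Let $J'$ be the corresponding connected group. The map $H'/J'W\to H/JW$ is proper. So there are a compact set $\Omega\subset H'$ and elements $\lambda_i\in\Lambda'\cap\Omega J'W$ which are pairwise distinct modulo $\Lambda_W$.

Let $w_0\in G$ act as $-1$ on a maximal split abelian subalgebra of $\fl$. It normalizes $L$ and each non-compact simple ideal of $\fl$, and it conjugates $P$ to the opposite parabolic subgroup. The set $Uw_0P$ is Zariski open, so its intersection $\Gamma^*$ with $\Gamma$ is Zariski dense.

Let $\gamma=uw_0p\in\Gamma^*$. By Lemma \ref{lem-good}, $\fj'+I(\fj')$ is an ideal of $\fp$ contained in $\fh'$. It follows that the group $J'_\gamma=uJ'u^{-1}$ satisfies
\[
J'_\gamma\subset H'\cap\gamma H'\gamma^{-1}\quad\hbox{and}\quad J'_\gamma W=J'W.
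\]
As $\Lambda_W$ is cocompact in $W$, there are $\omega_i\in\Lambda_W$ such that $\omega_i\lambda_i$ is bounded modulo $J'_\gamma$ on the right. The points $\omega_i\lambda_i\gamma H'$ are then bounded in $G/H'$. By Lemma \ref{lem-closed} they agree along a subsequence. Along this subsequence we have
\begin{equation}\label{eq-return}
\lambda_k^{-1}\lambda_i\in W\cdot(H'\cap\gamma H'\gamma^{-1})\quad\hbox{for all}\ i,k.
\end{equation}

Consider the algebraic subalgebra
\[
\fe=\bigcap_{\gamma\in\Gamma^*}\big(\fw+(\fh'\cap\Ad(\gamma)\fh')\big).
\]
It is normalized by $\Lambda$, and hence by $H$. Finitely many $\gamma$ suffice to cut it out. Arranging \eqref{eq-return} for all of these at once, we see that the intersection of $\Lambda$ with the connected group with Lie algebra $\fe$ is recurrent. The Zariski identity component of the Zariski closure of this intersection is one of the groups considered at the beginning of the proof. By minimality, $\fe=\fh'$.

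Let again $\gamma=uw_0p\in\Gamma^*$, and let $l\in L$ be the Levi component of $p$. The algebra $\fh'\cap\Ad(\gamma)\fh'$ lies in $\fp\cap\Ad(\gamma)\fp=\Ad(u)\fl$, and together with $\fw$ it spans $\fh'$. Hence $\fh'=\fr'\oplus\fw$ and $\fh'\cap\Ad(\gamma)\fh'=\Ad(u)\fr'$. This gives
\[
\Ad(u)\fr'\subset\fr'+\fw\quad\hbox{and}\quad\Ad(w_0^{-1})\fr'=\Ad(l)\fr',
\]
where the second relation is obtained by projecting $\Ad(w_0^{-1})\fr'\subset\Ad(p)\fh'$ to $\fl$. By Zariski density, both relations hold for all $u\in U$ and $l\in L$. The first one shows that $[\fu,\fr']\subset\fw$, and the second one that $\fr'$ is an ideal of $\fl$. So $\fr'$ is good. It is non-zero because $\Lambda'$ is recurrent.

Now, $I(\fr')_\BC$ is the smallest $\Lambda'$-invariant ideal of $\fw_\BC$ such that $\Lambda'$ acts unipotently on the quotient. It is therefore defined over $\BQ$. By Lemma \ref{lem-good}, it is horospherical.
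\end{proof}

\subsection{The remaining groups}
The restricted Weyl group fails to contain $-1$ exactly when the restricted root system is of type $A_r$ with $r\ge2$, of type $D_r$ with $r$ odd, or of type $E_6$. In these cases we show that the Galois conjugates of a good simple ideal are again good. The facts about nilpotent orbits used below can be found in \cite{CM}.

\begin{lem}\label{lem-ADE}
If $\fj\ne0$ and the restricted Weyl group of $G$ does not contain $-1$, then there is a $\Gamma$-rational horospherical subgroup.
\end{lem}

\begin{proof}
If $r=2$, then $P$ is a maximal parabolic subgroup, because $\fl$ has a non-compact simple ideal. Hence $I(\fj)=\fu$ and $W=U$, and we are done.

Assume that $r\ge3$. Then $\fg$ is either split or complex of type $A_r$, $D_r$ with $r\ge5$, or $E_6$, or else $\fg=\mathfrak{sl}_{r+1}(\BH)$. Let $h$ be the Coxeter number of a simple ideal of $\fg_\BC$. Denote by $\ell(\cdot)$ the number of positive roots of the complexification of a reductive algebra. Then $\ell(\fg)=n-r+\kappa$, where $\kappa=0$ in the split and complex cases. In the quaternionic case, $\kappa=r+1$ and $h=2r+2$.

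Let $t$ be the sum of $\dim\ft'$ and of the real rank of $\fs$. By (A) and \eqref{eq-hirsch} we have $D(\Lambda)\le t+\ell(\fs)+\dim\fw'$. So ($\star$) yields
\begin{equation}\label{eq-complex-count}
\ell(\fl)-\ell(\fs)+\dim(\fu/\fw')<t+\kappa.
\end{equation}
The center of $\fl$ contains an element $z$ which acts on $\fu$ with positive eigenvalues. It does not belong to $\fr$, because $\fr$ acts on $\fw$ with trace zero. Hence $t\le r-1$. Moreover, if $t=r-1$, then a maximal split abelian subalgebra of $\fg$ lies in $\fs+\ft'+\BR z$, and so normalizes every ideal of $\fs_\BC$.

By Lemma \ref{lem-good}, $\fs$ acts faithfully on $\fw$. The image of $\fh$ in $\mathfrak{gl}(\fw)$ is defined over $\BQ$, and so it has a semisimple Levi subalgebra defined over $\BQ$. Conjugating $\fr$ and $\fl$ by an element of $R_u(H)$, we may assume that this subalgebra is the image of $\fs$. The group $\Aut(\BC)$ then acts compatibly on $\fs_\BC$ and $\fw_\BC$. As an $\fs$-module,
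\[
\fg\cong\fs\oplus\fw\oplus\fw^*\oplus E,\quad\hbox{where}\quad E=\fl/\fs\oplus\fu/\fw\oplus(\fu/\fw)^*.
\]
An ideal of $\fs$ is good if and only if it acts trivially on $E$.

It suffices to show that $\sigma\fj_0$ acts trivially on $E_\BC$ for every simple ideal $\fj_0$ of $\fj_\BC$ and every $\sigma\in\Aut(\BC)$. Indeed, the sum of all these conjugates is then the complexification of a good ideal $\ff$ which is defined over $\BQ$. The horospherical algebra $I(\ff)$ is then defined over $\BQ$ as well.

Being an ideal of $\fl_\BC$, the algebra $\fj_0$ is generated by root vectors of $\fg_\BC$. Let $e\in\fj_0$ be one of them, let $x$ be the corresponding coroot, and set $y=\sigma x$. The orbit of $e$ in $\fg_\BC$ is a minimal nilpotent orbit, of dimension $2h-2$. On $\fg_\BC$ the element $x$ has $2h-3$ positive eigenvalues, of which $2h-4$ equal $1$. It acts trivially on $E_\BC$, and $x$ and $y$ have the same eigenvalues on $(\fs\oplus\fw\oplus\fw^*)_\BC$.

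Let $m$ be the number of positive eigenvalues of $y$ on $E_\BC$. We must show that $m=0$. Let $\CO\subset\fg_\BC$ be the orbit of $\sigma e$, and let $d_1\ge2h-4$ be the multiplicity of $1$ as an eigenvalue of $y$ on $\fg_\BC$. The element $y$ has $\frac12(\dim\CO+d_1)$ positive eigenvalues on $\fg_\BC$, and so
\begin{equation}\label{eq-m}
2m=(\dim\CO-2h+2)+(d_1-2h+4).
\end{equation}
If $\CO$ is minimal, then $m=0$. Suppose, for a contradiction, that it is not.

The number of positive eigenvalues of $y$ on $\fl_\BC$ is $\ell(\fl)$ minus the number of positive roots of the centralizer of $y$ in $\fl_\BC$, and similarly for $\fs_\BC$. So $y$ has at most $\ell(\fl)-\ell(\fs)$ positive eigenvalues on $(\fl/\fs)_\BC$. On the other two summands of $E_\BC$ together it has at most $\dim(\fu/\fw')$, by \eqref{eq-hirsch}. From \eqref{eq-complex-count} we get
\begin{equation}\label{eq-m-upper}
m<t+\kappa\le r-1+\kappa.
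\end{equation}

Suppose first that $\fg=\mathfrak{sl}_{r+1}(\BH)$, so that $h\ge8$. Either $\CO$ has partition $(2,2,1,\dots,1)$, in which case $\dim\CO=4h-8$ and $d_1=4h-16$, or else $\dim\CO\ge4h-6$. In both cases \eqref{eq-m} gives $m\ge h-2=r-1+\kappa$, contradicting \eqref{eq-m-upper}.

Suppose next that $\fg$ is complex and that $\sigma\fj_0$ projects non-trivially to both simple ideals of $\fg_\BC$. Then $\dim\CO\ge4h-4$ and $m\ge h-1\ge r$, which again contradicts \eqref{eq-m-upper}.

In the remaining cases $\kappa=0$, and $\sigma\fj_0$ lies in a single simple ideal $\fg'$ of $\fg_\BC$, of rank $r$. In type $A_r$ we have $\dim\CO\ge4h-8$, so that $m\ge r-2$. In type $D_r$ the partition $(3,1,\dots,1)$ is excluded because it has $d_1=0$. All the other non-minimal orbits have dimension at least $8r-20$, so that $m\ge2r-7\ge r-2$. In type $E_6$ we have $\dim\CO\ge32$, so that $m\ge5$.

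In each type, \eqref{eq-m-upper} forces $t=r-1$. So $\sigma\fj_0$ is normalized by a maximal split abelian subalgebra of $\fg$, whose complexification projects onto a Cartan subalgebra of $\fg'$. Thus $\sigma\fj_0$ is generated by root vectors of $\fg'$. As it is simply laced, $\sigma e$ is conjugate to one of them. Then $\CO$ is minimal after all, which is the desired contradiction.
\end{proof}

We can now finish the proof of Proposition \ref{horo}.

\begin{named}{Proposition \ref{horo}}
If $\Gamma$ is Zariski dense and $D(N_\Gamma(W_0))>n-r$ for some non-trivial $\Gamma$-rational subgroup $W_0$, then some horospherical subgroup of $G$ is $\Gamma$-rational.
\end{named}

\begin{proof}
We are in the situation ($\star$). If $\Lambda$ is not recurrent, apply Lemmas \ref{lem-dichotomy} and \ref{lem-torus}. If $\Lambda$ is recurrent, then $\fj\ne0$, and either Lemma \ref{lem-recurrent} or Lemma \ref{lem-ADE} applies.
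\end{proof}

Zariski density entered the proof of Theorem \ref{main} only in order to control the normalizers of unipotent subgroups. The same bound thus holds for every discrete torsion free subgroup which is not a lattice and contains no non-trivial unipotent element. Our argument says nothing about the borderline dimension $n-r$, and we do not know the answer to the following question from \cite{CMW2}.

\begin{quest*}
Suppose that $r\ge2$. Can a finitely generated, discrete, torsion free, Zariski dense subgroup of $G$ have homological dimension $n-r$ without being a lattice?
\end{quest*}

\end{document}
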